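\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}^{\hbar}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cL}{{\cal L}}
\newcommand{\Frac}{\operatorname{Frac}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{Deformations of commuting functions, caustics, and integrable systems which cannot be quantized}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section{Introduction}

A star product on a Poisson manifold $M$ is an associative $\C[[\hbar]]$-linear product
$$
f*g=fg+\sum_{k\geq 1}\hbar^k C_k(f,g)
$$
with unit $1$ and bidifferential operators $C_k$, such that
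$$
[f,g]=f*g-g*f=\hbar\{f,g\}+O(\hbar^2)
$$
\cite{BFFLS}. (We absorb the customary factor $i$ into $\hbar$.) Star products exist on symplectic manifolds \cite{DWL}, \cite{F}, on manifolds with a symplectic Lie algebroid \cite{NT}, and on all Poisson manifolds \cite{K}. These theorems quantize the phase space. They leave open whether a mechanical system on it keeps its conservation laws.

An {\bf integrable system} on a symplectic manifold of dimension $2n$ is a collection of generically independent functions $f_1,\ldots,f_n$ with $\{f_i,f_j\}=0$. A {\bf quantization} of it is a collection
$$
F_i=f_i+O(\hbar),\qquad [F_i,F_j]=0 .
$$
Whether every integrable system has a quantization is an old question, cf. \cite{H}, \cite{GvS}, \cite{ST}. In this paper we show that the answer is negative, already for polynomials on $\R^4$.

The question is one about Lie algebroids. The flows of the $f_i$ make the trivial bundle $E$ of rank $n$ into a Lie algebroid. If the $F_i$ commute up to some order in $\hbar$, then the next coefficients of the $[F_i,F_j]$ form a closed $E$-differential two-form in the sense of \cite{NT}. Its class in ${}^E H^2(M)$ is the obstruction to improving the $F_i$ by one more order; this is the anomaly of Garay and van Straten \cite{GvS}. The $E$-de Rham complex need not be locally acyclic, so an anomaly may occur even for a germ. However, it depends on all the choices made at lower orders, and a counterexample has to control all of them.

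What is known can be grouped as follows.
\begin{itemize}
\item {\it Explicit systems}\\
The Weyl quantizations of the $f_i$ often fail to commute. In the examples studied by Hietarinta \cite{H}, this is repaired by corrections of order $\hbar^2$.
\item {\it Systems coming from Lie theory}\\
The Hitchin system \cite{BD} and the shift of argument subalgebras of semisimple Lie algebras \cite{R} can be quantized.
\item {\it General criteria}\\
Garay and van Straten \cite{GvS} prove that the anomalies vanish under certain conditions on the cohomology of the system. A related obstruction theory is developed in \cite{ST}.
\item {\it A prescribed quantum Hamiltonian}\\
A Killing tensor need not give a symmetry of a given Laplace operator \cite{C}, \cite{DV}, \cite{MRS}. These obstructions do not allow arbitrary corrections to the operators.
\end{itemize}
We know of no earlier example in which the obstruction survives all corrections.

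\medskip

Let $y_1,y_2,\xi_1,\xi_2$ be canonical coordinates on $\R^4$. Put
$$
P=-y_1^2(y_1\xi_1+y_2\xi_2),\qquad Q=(1-y_2^2)\xi_2-y_1y_2\xi_1,
$$
\begin{equation}\label{poly}
H=P^2+y_1(1-y_2)Q^2,\qquad
K=\tfrac23P^3+y_1(1-y_2)PQ^2+\tfrac13y_1^3Q^3 .
\end{equation}
Our first result says that, however $H$ is quantized, it loses every integral other than itself.

\begin{thm}\label{main1}
The polynomials $H,K$ form an integrable system. Let $F=H+O(\hbar)$ be any element of the Weyl algebra $\C[y_1,y_2,\xi_1,\xi_2][[\hbar]]$. Then every element commuting with $F$ has the form $\sum_{n\geq 0}\hbar^nP_n(F)$, where the $P_n$ are polynomials in one variable. The same holds if the coefficients are allowed to be rational in $y_1,y_2$.

In particular, let $L$ be a differential operator with rational coefficients and principal symbol $H$. The only differential operators with rational coefficients commuting with $L$ are the polynomials in $L$.
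\end{thm}

The system (\ref{poly}) is a geodesic flow, and it belongs to a family depending on an arbitrary function. Let $u(x,t)$ be a solution of the Hopf equation
\begin{equation}\label{hopf}
u_t+uu_x=0 .
\end{equation}
Let $p,q$ be the momenta conjugate to $x,t$. Then
\begin{equation}\label{HK}
H=p^2+uq^2,\qquad K=\tfrac23p^3+upq^2+\tfrac13q^3
\end{equation}
Poisson commute. Where $u>0$, the function $K$ is a cubic integral of the Riemannian metric $dx^2+u^{-1}dt^2$. One obtains (\ref{poly}) from $u=\sqrt{t^2+2x}-t$.

For the pair $(H,K)$ the obstruction is local, and extra degrees of freedom do not remove it.

\begin{thm}\label{main2}
Let $u$ be a solution of {\rm(\ref{hopf})} near a point $m$ of the plane. Assume that the Taylor series of $u_{xx}$ at $m$ is not zero. Let $Y$ be any Poisson manifold, possibly a point, and let $y\in Y$. Fix any star product near the point $(m,0,y)$ of $T^*\R^2\times Y$. Then there are no $F=H+O(\hbar)$ and $G=K+O(\hbar)$ with
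$$
[F,G]=O(\hbar^6).
$$
This holds for smooth coefficients, for holomorphic ones, and for formal power series at $(m,0,y)$.
\end{thm}

Thus non-quantizable polynomial integrable systems exist on $\R^{2n}$ for every $n\geq 2$: add $\xi_3,\ldots,\xi_n$ to (\ref{poly}). Also, on no open subset of the half-plane $x>0$ is there a commuting pair of differential operators, or of semiclassical pseudodifferential operators with classical symbols, whose principal symbols are (\ref{HK}) with $u=\sqrt{t^2+2x}-t$.

\begin{corollary}\label{env}
Let $\mathfrak g$ be a finite dimensional complex Lie algebra containing the five-dimensional Heisenberg algebra, for instance $\mathfrak{sl}_N$ with $N\geq 4$. There are three Poisson commuting homogeneous elements of $S(\mathfrak g)$ which are not the symbols of commuting elements of $U(\mathfrak g)$.
\end{corollary}

Theorem \ref{main2} is sharp in three respects (section \ref{sharp}). The bound $O(\hbar^5)$ can be achieved. The system can be quantized if $u_{xx}$ vanishes identically. Finally, any integrable system can be quantized near a point where its rank drops by at most one.

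\medskip

The basic tool is an expansion along the {\bf caustic} of $u$, the curve on which $u_x$ becomes infinite. Let $\Delta=1/u_x$. After a conjugation we may write $F=H+\sum\hbar^nV_n$ with $V_n$ independent of $p$. Then $V_n$ satisfies a transport equation whose left hand side is divisible by $q^2$. The arbitrary functions which appear on solving these equations produce only mild poles at $\Delta=0$. The third order term of the Moyal bracket forces $V_2$ to have a pole of order exactly four. This in turn produces a pole of order ten in the equation for $V_4$, and its coefficient is not divisible by $q^2$.

In Theorem \ref{main2} the point $m$ is not on the caustic, and the $V_n$ are only formal series at $m$. We reach the caustic by an argument from differential algebra: the $V_n$ are obtained by successive quadratures, and every such tower of quadratures can be embedded in a ring of expansions at $\Delta=0$.

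\begin{remark}
\begin{em}
No novelty is claimed for the classical system. If $q$ is treated as a constant in $H$, and the term $q^3/3$ of $K$ is changed accordingly, it is the dispersionless Lax pair of the KdV equation. Metrics with polynomial integrals are described in semi-geodesic coordinates by the quasi-linear systems of Bialy and Mironov \cite{BM}, and ours are simple waves of this kind. The leading poles computed below are the first terms of the formal solution of the first Painlev\'e equation. Its appearance at a caustic is familiar from the work of Dubrovin \cite{Dub} and from the string equation \cite{Dou}, and it suggested the example. None of these results is used in the proofs.
\end{em}
\end{remark}

\section{The classical system and its deformations}

\subsection{The algebras}

Let $S$ be a commutative $\C$-algebra with two commuting derivations $\partial_x,\partial_t$. Let $u\in S$ satisfy (\ref{hopf}). We call $\partial_x,\partial_t$ the {\bf position derivatives} and put
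$$
\Lambda=\overleftarrow{\partial_p}\overrightarrow{\partial_x}
-\overleftarrow{\partial_x}\overrightarrow{\partial_p}
+\overleftarrow{\partial_q}\overrightarrow{\partial_t}
-\overleftarrow{\partial_t}\overrightarrow{\partial_q},
\qquad \{f,g\}=\Lambda(f,g).
$$
Every term of $\Lambda^a(f,g)$ contains exactly $a$ position derivatives. For the functions (\ref{HK}) one finds
$$
\{H,K\}=-q^4(u_t+uu_x)=0 .
$$

To accommodate the factor $Y$, fix auxiliary variables $z=(z_1,\ldots,z_l)$, $l\geq 0$. Fix also an associative product $\sum_b\hbar^bC_b$ on $\C[[z]][[\hbar]]$ with unit $1$, where the $C_b$ are continuous and $C_0$ is the usual product. The reader interested only in Theorem \ref{main1} may take $l=0$.

\begin{definition}
\begin{em}
The algebra $\A(S)$ is $S[[p,q,z]][[\hbar]]$, with the tensor product of the Moyal product $\exp(\hbar\Lambda/2)$ and the product $\sum\hbar^bC_b$.
\end{em}
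\end{definition}

In this algebra
\begin{equation}\label{moyal}
\begin{split}
\frac1\hbar[f,g]={}&\{f,g\}+\frac{\hbar^2}{24}\Lambda^3(f,g)+\frac{\hbar^4}{1920}\Lambda^5(f,g)+\ldots\\
&+\sum_{a\geq0,\ b\geq1}\hbar^{a+b-1}\Theta_{ab}(f,g).
\end{split}
\end{equation}
Here $\Theta_{ab}$ is built from $\Lambda^a$ and $C_b$. It contains $a$ position derivatives, and it vanishes if $f$ or $g$ does not depend on $z$.

\subsection{A normal form}

Write an element of $S[[p,q,z]]$ as $k=\sum k_{ij}p^iq^j$, with $k_{ij}\in S[[z]]$ and $k_{ij}=0$ for $j<0$. We have
\begin{equation}\label{Hk}
\{H,k\}=2pk_x+2uqk_t-u_xq^2k_p-u_tq^2k_q .
\end{equation}
The coefficient of $p^{i+1}q^j$ in this expression is
\begin{equation}\label{rec}
2\partial_xk_{ij}+\bigl(2u\partial_t-(j-1)u_t\bigr)k_{i+1,j-1}-(i+2)u_xk_{i+2,j-2}.
\end{equation}

\begin{lemma}\label{normal}
Assume that $\partial_x:S\to S$ is surjective. Let $F=H+O(\hbar)$ be an element of $\A(S)$. There is an automorphism of $\A(S)$, equal to the identity modulo $\hbar$, which takes $F$ to
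\begin{equation}\label{Fform}
H+\sum_{n\geq1}\hbar^nV_n,\qquad V_n\in S[[q,z]].
\end{equation}
\end{lemma}

{\em Proof}. By (\ref{rec}) and induction on $j$, every element of $S[[p,q,z]]$ has the form $\{H,h\}+V$ with $V$ independent of $p$. The automorphism $\exp(\hbar^{n-1}\operatorname{ad}h)$ changes $F$ by $-\hbar^n\{H,h\}+O(\hbar^{n+1})$. Apply such automorphisms for $n=1,2,\ldots$ in turn. \hfill$\Box$

\subsection{The equations for a commuting pair}

Let $\varphi$ be a polynomial in two variables, with partial derivatives $\varphi_1,\varphi_2$. Put
$$
\Phi=\varphi(H,K),\qquad \psi=\varphi_2(H,K),\qquad \chi=\varphi_1(H,K)+p\psi .
$$
The basic case is $\Phi=K$, $\psi=1$, $\chi=p$. Define the {\bf transport operator}
$$
\cL V=V_t+uV_x+u_xV .
$$

\begin{lemma}\label{linear}
If $V$ does not depend on $p$, then for every $k$
$$
\{V,\Phi\}+\{H,\chi V+k\}=\{H,k\}-\psi q^2\cL V .
$$
\end{lemma}

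{\em Proof}. Since $H$ Poisson commutes with functions of $H$ and $K$,
$$
\{V,\Phi\}+\{H,\chi V\}=\psi\bigl(\{V,K\}+\{H,pV\}\bigr).
$$
It remains to add the two expressions
\begin{align*}
\{V,K\}&=-(2p^2+uq^2)V_x-(2upq+q^2)V_t+u_tpq^2V_q,\\
\{H,pV\}&=2p^2V_x+2upqV_t-u_xq^2V-u_tpq^2V_q .
\end{align*}
Their sum is $-q^2\cL V$. \hfill$\Box$

\medskip

Let $F$ have the form (\ref{Fform}), and let
$$
G=\Phi+\sum_{n\geq1}\hbar^ng_n,\qquad g_n=\chi V_n+k_n ;
$$
the second equation defines $k_n$. By (\ref{moyal}) and Lemma \ref{linear}, the condition $[F,G]=O(\hbar^6)$ is equivalent to
\begin{equation}\label{eqn}
\{H,k_n\}-\psi q^2\cL V_n=\rho_n,\qquad n=1,2,3,4,
\end{equation}
where $\rho_1=0$ and
\begin{align}
-\rho_2={}&\{V_1,g_1\}+\tfrac1{24}\Lambda^3(H,\Phi)+\theta_2,\label{r2}\\
-\rho_3={}&\{V_1,g_2\}+\{V_2,g_1\}
+\tfrac1{24}\bigl(\Lambda^3(V_1,\Phi)+\Lambda^3(H,g_1)\bigr)+\theta_3,\label{r3}\\
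-\rho_4={}&\{V_1,g_3\}+\{V_2,g_2\}+\{V_3,g_1\}+\tfrac1{1920}\Lambda^5(H,\Phi)\notag\\
&+\tfrac1{24}\bigl(\Lambda^3(V_2,\Phi)+\Lambda^3(V_1,g_1)+\Lambda^3(H,g_2)\bigr)+\theta_4 .\label{r4}
\end{align}
The term $\theta_n$ is the sum of the $\Theta_{ab}(V_i,g_j)$ over all $a\geq 0$ and $i,j,b\geq1$ with $i+j+a+b-1=n$.

\section{Expansions at the caustic}

\subsection{The ring of expansions}\label{ring}

The following computation motivates the definitions. Let $u$ solve (\ref{hopf}), with $u_{xx}\neq0$, and put
\begin{equation}\label{hodo}
D=\partial_t+u\partial_x,\qquad \Delta=1/u_x,\qquad r=\Delta-t .
\end{equation}
Then $Du=0$ and $Du_x=-u_x^2$. Hence $D\Delta=1$ and $Dr=0$. Moreover $r_x=-\Delta^2u_{xx}\neq0$. So $r,t$ can be used as coordinates, with coordinate vector fields $\partial_r=r_x^{-1}\partial_x$ and $D$. In these coordinates $u$ depends on $r$ only, and the caustic is the line $\Delta=r+t=0$.

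\begin{definition}
\begin{em}
Let $\Omega\supset\C(t)$ be a field with a $\C$-linear derivation $a\mapsto a'$ such that $t'=1$. The {\bf ring of expansions} is
$$
\cR=\cR_\Omega=\Omega((\Delta))[\ell],
$$
where $\ell$ is a variable which plays the role of $\log\Delta$. Let $\partial_r$ be the continuous $\Omega$-linear derivation with $\partial_r\Delta=1$ and $\partial_r\ell=1/\Delta$. Let $D$ be the sum of $\partial_r$ and the derivation $'$ acting on the coefficients. Put $r=\Delta-t$. The elements of
$$
\cR_m=\Delta^{-m}\Omega[[\Delta]][\ell]
$$
are said to be of {\bf order at most $m$}. A series in $p,q,z$ has order at most $m$ if all its coefficients do. We write $f\equiv_m g$ if $f-g$ has order at most $m$.
\end{em}
\end{definition}

The derivations $\partial_r$ and $D$ commute, and their roles are symmetric. Indeed, the map
$$
a\mapsto\sum_{j\geq0}\frac{(-\Delta)^j}{j!}\,a^{(j)}
$$
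is an isomorphism of $\Omega$ onto a subfield $\tilde\Omega\subset\Omega[[\Delta]]$ which contains $r$ and is killed by $D$. We have $\Omega[[\Delta]]=\tilde\Omega[[\Delta]]$ and $\cR=\tilde\Omega((\Delta))[\ell]$. In this presentation $D$ is linear over the coefficients, and $\partial_r$ is the sum of $D$ and a derivation of $\tilde\Omega$. Thus the presentation is of the same form as the first one, with $(t,\partial_r,D)$ replaced by $(r,D,\partial_r)$.

Integrating term by term in the two presentations, we get the following facts.
\begin{itemize}
\item[(a)] Both $\partial_r$ and $D$ are surjective on $\cR$, and they map $\cR_m$ to $\cR_{m+1}$. Their kernels on the field of fractions $\Frac\cR$ are $\Omega$ and $\tilde\Omega$.
\item[(b)] Let $m\geq0$. If $\partial_rf\in\cR_{m+1}$ or $Df\in\cR_{m+1}$, then $f\in\cR_m$.
\end{itemize}

For the rest of this section, fix $u\in\tilde\Omega$ with $\partial_ru\neq0$. Put
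\begin{equation}\label{der}
c=(\partial_ru)^{-1},\qquad \partial_x=\frac c\Delta\,\partial_r,\qquad \partial_t=D-u\partial_x .
\end{equation}
Every non-zero element of $\tilde\Omega$, in particular $c$, is a unit of $\Omega[[\Delta]]$. One checks that $\partial_x$ and $\partial_t$ commute, that $u_x=1/\Delta$, and that (\ref{hopf}) holds. The derivation $\partial_x$ is surjective, and
\begin{equation}\label{LD}
\cL V=\Delta^{-1}D(\Delta V).
\end{equation}

A position derivative raises the order by at most two, while $D$ raises it by at most one. Hence, if $f$ has order at most $m$ and $n=a+b$, then
\begin{equation}\label{lead}
\partial_x^a\partial_t^bf\in\cR_{m+2n},\qquad
\partial_x^a\partial_t^bf\equiv_{m+2n-1}(-u)^b\partial_x^nf .
\end{equation}
For polynomials in $u$ we gain one order, because $u_x$ and $u_t=-uu_x$ have order at most one:
\begin{itemize}
\item[(c)] The series $H,\Phi,\psi,\chi$ have order at most $0$. Their position derivatives of order $n\geq1$ lie in $\cR_{2n-1}[[p,q]]$.
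\end{itemize}
By (\ref{lead}), the leading poles of $\Lambda^n$ involve only $\partial_x$ and the derivative in the momenta
$$
\delta=\partial_p-u\partial_q .
$$

\subsection{The characteristic line}

We have
$$
\delta H=2(p-u^2q),\qquad \delta K=2p(p-u^2q),\qquad \delta^3H=0,\qquad \delta^3K=4(1+u^3).
$$
Denote by $f^\flat$ the result of substituting $p=u^2q$ in $f$. This operation is a ring homomorphism, and it does not raise the order. Put
$$
\eta=\tfrac16(1+u^3).
$$
This is a non-zero element of $\tilde\Omega$, as $u$ is not constant. Since $(\delta H)^\flat=(\delta K)^\flat=0$, the chain rule gives
\begin{equation}\label{flat}
(\delta\chi)^\flat=\psi^\flat,\qquad \tfrac1{24}(\delta^3\Phi)^\flat=\eta\,\psi^\flat .
\end{equation}

\begin{lemma}\label{cancel}
Assume that the polynomial $\varphi_2$ is not zero. Let $f\in\cR[[q,z]]$ have order at most $m$. If $\psi^\flat f\equiv_{m-1}0$, then $f\equiv_{m-1}0$.
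\end{lemma}

{\em Proof}. We have
$$
H^\flat=u(u^3+1)q^2,\qquad K^\flat=\tfrac13(u^3+1)(2u^3+1)q^3 .
$$
So $(K^\flat)^2/(H^\flat)^3$ is a non-constant rational function of $u$. The constant term of $u\in\Omega[[\Delta]]$ has non-zero derivative, hence is transcendental over $\C$. It follows that $H^\flat$ and $K^\flat$ are algebraically independent over $\C$ modulo $\Delta$. Therefore $\psi^\flat$ is not zero modulo $\Delta$. Finally, the series of order at most $m$, modulo those of order at most $m-1$, form a free module of rank one over the domain $\Omega[\ell][[q,z]]$. \hfill$\Box$

\subsection{The linear estimate}

\begin{lemma}\label{estimate}
Assume that $\varphi_2\neq0$. Let $V\in\cR[[q,z]]$ and $k\in\cR[[p,q,z]]$ satisfy
$$
\{H,k\}-\psi q^2\cL V=\rho,
$$
where $\rho$ has order at most $m$ and $m\geq2$. Then the orders of $k$, $V$ and $\cL V$ are at most $m-2$, $m-1$ and $m$ respectively. Moreover
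\begin{equation}\label{online}
-\psi^\flat q^2\cL V\equiv_{m-1}\rho^\flat .
\end{equation}
\end{lemma}

{\em Proof}. Each monomial in $z$ can be treated separately, so we may ignore $z$. By (\ref{Hk}) and (\ref{lead}), if $k$ has order at most $M-2$, then
\begin{equation}\label{Htop}
\{H,k\}\equiv_{M-1}2(p-u^2q)k_x .
\end{equation}

Let $\psi_0$ be the lowest homogeneous component of $\psi$ with respect to $p,q$, and let $d$ be its degree. It is itself a non-zero polynomial in $H,K$, so Lemma \ref{cancel} applies to it. Let $\kappa$ be the component of degree $n$ of $k$. Let $w$ be the coefficient of $q^{j}$ in $\cL V$, where $j=n-1-d$; if $j<0$, the terms with $w$ are absent below. We prove by induction on $n$ that $\kappa$ and $w$ have orders at most $m-2$ and $m$.

By the induction hypothesis, the component of degree $n+1$ of the equation says
$$
\{H,\kappa\}-\psi_0q^{j+2}w\equiv_m0 .
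$$
The form $\kappa$ has finitely many coefficients. So there is a least $M\geq m$ such that $\kappa$ has order at most $M-2$ and $w$ has order at most $M$. Suppose that $M>m$. By (\ref{Htop}),
$$
2(p-u^2q)\kappa_x\equiv_{M-1}\psi_0q^{j+2}w .
$$
Substituting $p=u^2q$ and using Lemma \ref{cancel}, we get $w\equiv_{M-1}0$. Then $\kappa_x\equiv_{M-1}0$, that is, $\partial_r\kappa\equiv_{M-2}0$. Since $M\geq3$, property (b) gives $\kappa\equiv_{M-3}0$. This contradicts the choice of $M$, and the induction is complete.

By (\ref{LD}), $D(\Delta V)$ has order at most $m-1$. So $V$ has order at most $m-1$, by (b). Finally, (\ref{online}) follows from (\ref{Htop}) with $M=m$. \hfill$\Box$

\subsection{The anomaly}

\begin{thm}\label{anomaly}
Assume that $\varphi_2\neq0$. There are no $F=H+O(\hbar)$ and $G=\varphi(H,K)+O(\hbar)$ in $\A(\cR)$ such that $[F,G]=O(\hbar^6)$.
\end{thm}

{\em Proof}. Suppose that there are. By Lemma \ref{normal} we may assume that $F$ has the form (\ref{Fform}). We go through the equations (\ref{eqn}) in turn. Throughout we use (\ref{lead}) and (c).

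\medskip

1. {\bf First order.} Apply Lemma \ref{estimate} with $m=2$. It shows that $V_1$ and $g_1$ have order at most $1$.

\medskip

2. {\bf Second order.} In (\ref{r2}), the terms $\{V_1,g_1\}$ and $\theta_2$ have order at most $4$.

Consider $\Lambda^3(H,\Phi)$. The terms in which all three position derivatives fall on $\Phi$ vanish, because $H$ is quadratic in the momenta. The terms in which they are shared between $H$ and $\Phi$ have order at most $1+3=4$. The remaining terms give
$$
\Lambda^3(H,\Phi)\equiv_4-q^2u_{xxx}\,\delta^3\Phi,\qquad u_{xxx}\equiv_4 3c^2\Delta^{-5}.
$$
Thus $\rho_2$ has order at most $5$, and by (\ref{flat})
$$
\rho_2^\flat\equiv_4 3\eta c^2\Delta^{-5}\,\psi^\flat q^2 .
$$
By Lemma \ref{estimate}, the orders of $k_2$, $V_2$ and $g_2$ are at most $3$, $4$ and $4$. By (\ref{online}) and Lemma \ref{cancel}, $\cL V_2\equiv_4-3\eta c^2\Delta^{-5}$. In other words,
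$$
D(\Delta V_2)\equiv_3-3\eta c^2\Delta^{-4}.
$$
Since $D$ kills $\eta$ and $c$, and $D\Delta=1$, property (b) gives
\begin{equation}\label{V2}
V_2\equiv_3 v,\qquad g_2\equiv_3\chi v,\qquad\mbox{where }\ v=\eta c^2\Delta^{-4}.
\end{equation}
Note that $v$ depends neither on $p,q,z$ nor on any choices.

\medskip

3. {\bf Third order.} In (\ref{r3}), the two brackets have order at most $1+4+2=7$. The two terms with $\Lambda^3$ have order at most $1+6=7$, and $\theta_3$ has order at most $5$. By Lemma \ref{estimate}, $V_3$ and $g_3$ have order at most $6$.

\medskip

4. {\bf Fourth order.} The following terms of (\ref{r4}) have order at most $9$.
\begin{itemize}
\item $\{V_1,g_3\}$ and $\{V_3,g_1\}$: the bound is $1+6+2=9$.
\item $\Lambda^3(V_1,g_1)$: the bound is $1+1+6=8$.
\item $\Lambda^3(H,g_2)$: at least one position derivative falls on $H$, so the bound is $4+6-1=9$.
\item $\Lambda^5(H,\Phi)$: the bound is $2\cdot5-1=9$.
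\item $\theta_4$: the bounds for $(i,j)=(1,1),(1,2),(1,3),(2,2)$ are $6,7,7,8$, and the same holds with $i$ and $j$ interchanged.
\end{itemize}
In the two remaining terms we may, by (\ref{V2}), replace $V_2$ by $v$ and $g_2$ by $\chi v$. Since $v$ does not depend on the momenta,
$$
\{v,\chi v\}\equiv_9-vv_x\,\delta\chi,\qquad \Lambda^3(v,\Phi)\equiv_9-v_{xxx}\,\delta^3\Phi .
$$
So $\rho_4$ has order at most $10$, and by (\ref{flat})
$$
\rho_4^\flat\equiv_9\psi^\flat\,(vv_x+\eta v_{xxx}).
$$
By (\ref{der}),
$$
v_x\equiv_5-4\eta c^3\Delta^{-6},\qquad
v_{xx}\equiv_7 24\,\eta c^4\Delta^{-8},\qquad
v_{xxx}\equiv_9-192\,\eta c^5\Delta^{-10}.
$$
Hence $vv_x+\eta v_{xxx}\equiv_9-196\,\eta^2c^5\Delta^{-10}$. Now (\ref{online}) and Lemma \ref{cancel} give
$$
q^2\cL V_4\equiv_9 196\,\eta^2c^5\Delta^{-10}.
$$
Put $q=0$. The left hand side vanishes. The right hand side is not of order at most $9$, because $\eta$ and $c$ are units. This is a contradiction. \hfill$\Box$

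\section{The polynomial system}

\subsection{Coordinates}

In this section $l=0$ and $u=\sqrt{t^2+2x}-t$, so that $x=ut+u^2/2$. Then (\ref{hopf}) holds, $\Delta=u+t$, and $r=u$. Put
$$
y_1=\frac1\Delta,\qquad y_2=\frac t\Delta;\qquad\mbox{equivalently,}\qquad
x=\frac{1-y_2^2}{2y_1^2},\qquad t=\frac{y_2}{y_1}.
$$
Then $\C(y_1,y_2)=\C(u,t)$, and
$$
u=\frac{1-y_2}{y_1},\qquad
\partial_x=-y_1^2(y_1\partial_{y_1}+y_2\partial_{y_2}),\qquad
\partial_t=y_1\bigl((1-y_2^2)\partial_{y_2}-y_1y_2\partial_{y_1}\bigr).
$$
So the momenta are $p=P$ and $q=y_1Q$, and (\ref{HK}) becomes (\ref{poly}). In particular the polynomials (\ref{poly}) Poisson commute. The caustic is the line at infinity of the $(y_1,y_2)$-plane.

\subsection{Classical integrals}

\begin{proposition}\label{integrals}
The functions $H,K$ are independent. Every $\Phi\in\C(u,t)[p,q]$ with $\{H,\Phi\}=0$ is a polynomial in $H$ and $K$ with constant coefficients.
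\end{proposition}

{\em Proof}. If $H=0$, then $K=q^2(up+q)/3$. So, at any point with $u\neq0$ and $u^3\neq-1$, the forms $H,K$ have no non-trivial common zero. They therefore define a finite surjective map from the $(p,q)$-plane to $\C^2$. This proves independence. It also shows that a rational function of $H,K$ which is polynomial in $p,q$ is a polynomial in $H,K$. It remains to show that every rational integral of $H$ lies in $\Bbbk=\C(H,K)$.

We have $u=(H-p^2)/q^2$, and
$$
q^3=\gamma(p),\qquad \gamma(p)=p^3-3Hp+3K .
$$
So $\C(u,t,p,q)={\mathbb E}(T)$, where ${\mathbb E}=\Bbbk(p,q)$ is the function field of a smooth cubic curve over $\Bbbk$, and $T=t/q^2$ is transcendental over $\mathbb E$. In this proof a dot denotes the $\Bbbk$-linear derivation $-\Delta q^{-2}\{H,\cdot\,\}$. Then
$$
\dot p=1,\qquad \dot q=-u,\qquad \dot t=-\frac{2u(u+t)}{q},
$$
and hence
$$
\dot T=-\frac{2u^2}{q^3}=-\frac{2\dot\gamma^2}{9q^7}
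=-\frac p{q^4}+\frac16\Bigl(\frac{\dot\gamma}{q^4}\Bigr)^{\textstyle\cdot}.
$$
The field of constants of $\mathbb E$ is $\Bbbk$. Adjoining a primitive creates no new constants unless the integrand already has a primitive in the field \cite{Kol}. So it is enough to show that $p/q^4$ has no primitive in $\mathbb E$.

The derivation preserves the decomposition ${\mathbb E}=\bigoplus_{i=0}^2\Bbbk(p)q^{-i}$. So if there is a primitive, there is one of the form $f/q$ with $f\in\Bbbk(p)$, and then
$$
\dot f\gamma-\tfrac13f\dot\gamma=p .
$$
A pole of $f$ would give a pole on the left, whether or not it is a root of $\gamma$. So $f$ is a polynomial. If its degree $n$ is not $1$, the left hand side has degree $n+2$, which is impossible. If $f=\alpha p+\beta$, the equation reads
$$
\alpha(3K-2Hp)-\beta(p^2-H)=p .
$$
This forces $\beta=0$, and then $\alpha=0$, a contradiction. \hfill$\Box$

\subsection{Proof of Theorem \ref{main1}}

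Let $\cal W$ be $\C(y_1,y_2)[\xi_1,\xi_2][[\hbar]]$ with the Moyal product. It is the $\hbar$-adic completion of the Rees algebra of differential operators with rational coefficients. Use Weyl ordering with respect to the commuting vector fields $\partial_x,\partial_t$ instead of $\partial_{y_1},\partial_{y_2}$. This identifies $\cal W$, compatibly with symbols, with $\C(u,t)[p,q][[\hbar]]$ carrying the Moyal product defined by $\Lambda$.

Take $\Omega=\C(t)$, and let $u=r=\Delta-t$ in $\cR$. Laurent expansion in $\Delta$ embeds $\C(u,t)$ in $\cR$, compatibly with $\partial_x$ and $\partial_t$. So $\cal W$ is a subalgebra of $\A(\cR)$.

Let $F=H+O(\hbar)$ and $G$ be commuting elements of $\cal W$. By Proposition \ref{integrals}, $G=\varphi(H,K)+O(\hbar)$ for a polynomial $\varphi$. By Theorem \ref{anomaly}, $\varphi_2=0$. Hence $G=P_0(F)+\hbar G_1$ for some polynomial $P_0$, and $G_1$ again commutes with $F$. Iterating, we get $G=\sum\hbar^nP_n(F)$. This proves the theorem for rational coefficients, and therefore for polynomial ones.

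Finally, let $N$ be a differential operator of order $n$ commuting with $L$. Apply the above to $F=\hbar^2L$ and $G=\hbar^nN$. The principal symbol of $N$ is a polynomial in $H$, hence a multiple of a power of $H$. Subtract the same multiple of that power of $L$, and use induction on $n$. \hfill$\Box$

\section{The local theorem}

\subsection{Splitting off the auxiliary variables}

Let $m=(x_0,t_0)$, and put $S_0=\C[[x-x_0,t-t_0]]$. A star product acts on Taylor series, so it suffices to prove the formal version of Theorem \ref{main2}. We recall the standard quantum form of the Darboux--Weinstein theorem.

\begin{lemma}\label{split}
Consider on $S_0[[p,q,z]]$ the sum of the bracket $\Lambda$ and a Poisson bracket in the variables $z$. Every star product for this bracket is isomorphic to $\A(S_0)$, for a suitable product $\sum\hbar^bC_b$, by a map equal to the identity modulo $\hbar$.
\end{lemma}

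{\em Proof}. Write $w=(x-x_0,t-t_0,p,q)$. Suppose that lifts $\hat w_a$ of the $w_a$ satisfy the canonical commutation relations modulo $\hbar^{n+1}$, $n\geq1$. By the Jacobi identity, the errors of order $\hbar^{n+1}$ form a closed two-form in $w$. By the formal Poincar\'e lemma we can remove them, changing the $\hat w_a$ by $O(\hbar^n)$. So there are lifts satisfying the relations exactly.

In the same way, each $f\in\C[[z]]$ has a lift $\hat f$ commuting with all the $\hat w_a$; now the errors are closed one-forms. If we always take the primitive which vanishes at $w=0$, the map $f\mapsto\hat f$ is linear and continuous, and $\hat1=1$. It identifies $\C[[z]][[\hbar]]$ with the centralizer of the $\hat w_a$, and this defines the $C_b$. Multiplying Weyl ordered monomials in the $\hat w_a$ by elements of the centralizer gives a homomorphism from $\A(S_0)$. It is the identity modulo $\hbar$, hence an isomorphism. \hfill$\Box$

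\subsection{Continuation to the caustic}

Let $\mathbb F$ be the field of fractions of $S_0$, and let $u\in S_0$ satisfy (\ref{hopf}), with $u_{xx}\neq0$. Define $D$, $\Delta$, $r$ by (\ref{hodo}), and put $\partial_r=r_x^{-1}\partial_x$. The derivations $\partial_r,D$ of $\mathbb F$ are dual to $dr,dt$, so they commute. Also $r,t$ are algebraically independent, and the formulas (\ref{der}) hold in $\mathbb F$. Below, ``differential'' refers to $\partial_r$ and $D$.

\begin{definition}
\begin{em}
A {\bf continuation} is an embedding of differential fields
$$
\iota:{\mathbb L}\to\Frac\cR_\Omega,\qquad \C(r,t)\subset{\mathbb L}\subset{\mathbb F},
$$
which is $\C$-linear and satisfies $\iota(r)=r$, $\iota(t)=t$. An element $g\in\mathbb F$ is {\bf tame} for $\iota$ if $g\in\mathbb L$ and $\iota(g)\in\cR_\Omega$.
\end{em}
\end{definition}

The tame elements form a differential ring containing $1/\Delta$. There is an obvious continuation with ${\mathbb L}=\C(r,t)$ and $\Omega=\C(t)$. We say that one continuation extends another if both $\mathbb L$ and $\Omega$ are enlarged, compatibly with $\iota$. The union of a chain of extensions is again a continuation.

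\begin{lemma}\label{cont}
Let $g\in\mathbb F$. Suppose that $\partial_rg$ or $Dg$ is tame for $\iota$. Then $g$ is tame for some extension of $\iota$.
\end{lemma}

{\em Proof}. By the symmetry described in section \ref{ring}, we may assume that $\partial_rg$ is tame. By property (a), there is $\hat g\in\cR_\Omega$ with $\partial_r\hat g=\iota(\partial_rg)$.

Put ${\mathbb B}=\Frac\cR_\Omega$. The ring ${\mathbb F}\otimes_{\mathbb L}{\mathbb B}$ is a non-zero differential algebra over $\mathbb Q$. A maximal differential ideal of such an algebra is prime. Passing to the field of fractions of the quotient, we get a differential field $\mathbb M$ which contains both $\mathbb F$ and $\mathbb B$ over $\mathbb L$.

The element $a=g-\hat g$ of $\mathbb M$ is killed by $\partial_r$. Let
$$
\Omega_1=\Omega(a,Da,D^2a,\ldots)\subset{\mathbb M}.
$$
This field is killed by $\partial_r$. The derivation $D$ preserves it and extends the derivation of $\Omega$.

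In any extension of a field with a derivation, the original field and the constants of the extension are linearly disjoint over the original constants \cite{Kol}. Apply this to $\partial_r$, whose constants in $\mathbb B$ are $\Omega$. It shows that $\mathbb B$ and $\Omega_1$ are linearly disjoint over $\Omega$, both in $\mathbb M$ and in $\Frac\cR_{\Omega_1}$. So their composita in these two fields are both isomorphic, as differential fields, to $\Frac({\mathbb B}\otimes_\Omega\Omega_1)$.

The compositum in $\mathbb M$ contains the differential field generated by $\mathbb L$ and $g$. Thus this field embeds in $\Frac\cR_{\Omega_1}$. The embedding extends $\iota$ and sends $g$ to $\hat g+a\in\cR_{\Omega_1}$. \hfill$\Box$

\subsection{Proof of Theorem \ref{main2}}

Suppose that $F$ and $G$ exist. By Lemmas \ref{split} and \ref{normal}, we may assume that they lie in $\A(S_0)$ and that $F$ has the form (\ref{Fform}). Then the equations (\ref{eqn}) hold with $\Phi=K$ and $\psi=1$. We construct a continuation for which all the coefficients of $V_n$ and $k_n$, $n\leq4$, are tame.

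Since $Du=0$, Lemma \ref{cont} allows us to make $u$ tame. Then $\iota(u)\in\tilde\Omega$, and $\partial_r\iota(u)\neq0$ because $\iota$ is injective. Hence $c$ and $c^{-1}$ are tame as well. From now on the ring of tame elements is stable under $\partial_x$ and $\partial_t$, and $\iota$ commutes with these derivations.

We proceed by induction on $n$. The coefficients of $\rho_n$ are polynomials in position derivatives of $u$ and of the coefficients of $V_i,k_i$ with $i<n$. So they are tame.

The term $q^2\cL V_n$ does not contain $p$. Therefore (\ref{rec}) expresses $\partial_x$ of the coefficient of $p^iq^j$ in $k_n$ through $\rho_n$ and through coefficients of $k_n$ with smaller $j$. Since $\partial_r=c^{-1}\Delta\,\partial_x$, Lemma \ref{cont} and induction on $j$ make all the coefficients of $k_n$ tame. For each $j$ there are countably many of them, indexed by $i$ and by the monomials in $z$. We adjoin them one at a time and pass to the union.

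Next, (\ref{eqn}) and (\ref{LD}) give
$$
q^2D(\Delta V_n)=\Delta\bigl(\{H,k_n\}-\rho_n\bigr).
$$
Applying Lemma \ref{cont} again, we make all the coefficients of $V_n$ tame. This completes the induction.

Now apply $\iota$ to the coefficients. We obtain a solution of (\ref{eqn}) over $\cR_\Omega$. In other words, we obtain $F=H+O(\hbar)$ and $G=K+O(\hbar)$ in $\A(\cR_\Omega)$ with $[F,G]=O(\hbar^6)$. This contradicts Theorem \ref{anomaly}. \hfill$\Box$

\subsection{Enveloping algebras}

{\em Proof of Corollary \ref{env}}. Let $Y_1,Y_2,\Xi_1,\Xi_2,Z$ be a basis of the Heisenberg subalgebra, with $[\Xi_i,Y_j]=\delta_{ij}Z$. On the open set $Z\neq0$ of $\mathfrak g^*$, the functions $y_i=Y_i/Z$ and $\xi_i=\Xi_i$ satisfy the canonical Poisson relations, and they Poisson commute with $Z$. The polynomials (\ref{poly}) have degrees $6$ and $9$ in $y$, and they are homogeneous in $\xi$. So
$$
Z,\qquad Z^6H,\qquad Z^9K
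$$
are Poisson commuting homogeneous elements of $S(\mathfrak g)$.

Suppose that they are the symbols of commuting elements of $U(\mathfrak g)$. The Rees algebra of $U(\mathfrak g)$ defines a star product on $\mathfrak g^*$ \cite{G}. For this product we get commuting elements $F_0,F_1,F_2$, equal modulo $\hbar$ to the three polynomials.

Choose a point of $\mathfrak g^*$ at which $Z\neq0$, $Y_1\neq0$ and $\Xi_1=\Xi_2=0$. In its formal neighbourhood $F_0$ is invertible. So $F_0^{-6}*F_1$ and $F_0^{-9}*F_2$ commute, and their symbols are $H$ and $K$. By the splitting theorem \cite{W}, this neighbourhood is a Poisson product of the symplectic factor with coordinates $y,\xi$ and another factor. Since $u_{xx}=-y_1^3\neq0$, we have a contradiction with Theorem \ref{main2}. \hfill$\Box$

\section{Limits of the obstruction}\label{sharp}

\subsection{Points of corank one}

\begin{proposition}
Let $f_1,\ldots,f_n$ be an integrable system, and fix a star product. The system can be quantized near every point at which the rank of $df_1,\ldots,df_n$ is at least $n-1$.
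\end{proposition}

{\em Proof}. We may assume that $df_1,\ldots,df_{n-1}$ are independent. By the Darboux--Carath\'eodory theorem, there are canonical coordinates $y,\xi$ with $f_i=\xi_i$ for $i<n$. Then $f_n$ does not depend on $y_1,\ldots,y_{n-1}$. Hence the $f_i$ commute for the Moyal product, to which every star product is locally isomorphic. \hfill$\Box$

\medskip

In particular, a counterexample needs at least two degrees of freedom. For the system (\ref{HK}) with $u\neq0$, the local obstruction is confined to the zero section, since $dH\neq0$ elsewhere.

\subsection{The order of the anomaly}

\begin{proposition}
Let $u$ be any solution of {\rm(\ref{hopf})}. Locally there are $F=H+O(\hbar^2)$ and $G=K+O(\hbar^2)$ whose Moyal commutator is $O(\hbar^5)$.
\end{proposition}

{\em Proof}. Take $l=0$ and $V_n=g_n=0$ for $n\neq2$. Then $\rho_1=\rho_3=0$, and $\rho_2=-\Lambda^3(H,K)/24$ is a quadratic form in $p,q$. By (\ref{rec}), there is a linear form $k_2$ such that $\{H,k_2\}-\rho_2=q^2f(x,t)$. It remains to solve the transport equation $\cL V_2=f$. \hfill$\Box$

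\subsection{Solutions without a caustic curve}

Suppose that $u_{xx}$ vanishes identically. Then $u$ is either constant or, after a translation, equal to $x/t$. In the first case $H$ and $K$ have constant coefficients, and they commute for the Moyal product.

In the second case take, locally, $s=\frac23t^{3/2}$ as a new coordinate, with momentum $\sigma=q/\sqrt t$. (For real $t<0$, first change the signs of $x$ and $t$; this replaces $K$ by $-K$.) Then
$$
H=p^2+x\sigma^2,\qquad K=\tfrac23p^3+xp\sigma^2+\tfrac12s\sigma^3 .
$$
The only non-zero third derivative of $H$ is $H_{x\sigma\sigma}$. In the Moyal bracket it is paired with $K_{pss}$, which vanishes. So $H$ and $K$ commute for the Moyal product in these coordinates. Together with Theorem \ref{main2}, this settles the whole family.

\begin{corollary}
Let $u$ be an analytic solution of {\rm(\ref{hopf})} on a connected domain. The system {\rm(\ref{HK})} can be quantized near a given point of the zero section if and only if $u_{xx}$ vanishes identically.
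\end{corollary}

\end{document}
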